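\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{predl}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\pf}{\noindent\underline{\emph{Proof}:}\ }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\tr}{{\rm tr}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\gA}{{\mathfrak A}}
\newcommand{\gB}{{\mathfrak B}}
\newcommand{\SLN}{{\rm SL}(N,{\mathbb C})}

\begin{document}

\begin{center}
{\Large\bf Elliptic $R$-Matrices, IRF Models and\\[2mm] a Proof of Baxter's Corner Transfer Matrix Formula}
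\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove Baxter's corner transfer matrix formula for the local state probabilities of IRF models defined by unitary elliptic $R$-matrices. The proof works throughout the ordered regime and assumes nothing about the infinite lattice. We apply it to the restricted models related to $\SLN$-bundles with characteristic classes $\pm1$. The trivial class gives the formulae of Andrews--Baxter--Forrester and Jimbo--Miwa--Okado, and Baxter's order parameter of hard hexagons. The class $-1$ gives the Barber--Baxter magnetization of the eight-vertex model for $N=2$, and new formulae for $N>2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Elliptic solutions of the Yang--Baxter equation for $\SLN$ were found in a vertex form \cite{B72,Be} and in a dynamical form \cite{Fe}. Levin, Olshanetsky, Smirnov and Zotov \cite{LOSZ} included both in one family, labelled by the characteristic class $\zeta\in\mu_N$ of a bundle over the elliptic curve. They attached an interaction-round-a-face (IRF) model to each member of the family.

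The main question about such a model is the probability $P(a)$ of the local state $a$ in a given phase of the infinite lattice. Baxter's corner transfer matrix method \cite{B76}, \cite[Ch.~13]{Book} predicts the answer
\begin{equation}\label{ctm}
P(a)=\frac1Z\,S_a\sum_{{\bf e}\ {\rm starts\ at}\ a}e^{-2\kappa\,\cE({\bf e})}\,.
\end{equation}
The sum is over half-infinite one-dimensional paths. The energy $\cE$ is read off at zero temperature, and $\kappa$, $S_a$ come from the crossing relation. This formula is the source of the known order parameters of the eight-vertex model, of hard hexagons \cite{B80}, and of the restricted models \cite{ABF,JMO}.

Its derivation assumes that the transfer matrices of the quadrants have infinite-volume limits. It also assumes that these limits remain analytic for complex spectral parameter, where the weights are not positive. The vertex operator approach \cite{JM} takes the outcome as its starting point. The right side of (\ref{ctm}) has been analysed rigorously \cite{An,ABF,JMO,JMMO}. To our knowledge, its equality with the left side was a theorem only for free-fermion elliptic models, beginning with \cite{Y}. Results on interacting models concern other quantities, such as energy correlations near the Ising point \cite{BFM}, or the six-vertex degeneration \cite{IKMT,DK}.

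{\bf Our aim} is to prove (\ref{ctm}). This is done in Theorem \ref{main}, whose hypotheses involve only the finite matrix of Boltzmann weights. In Theorem \ref{sln} we verify them for the models in Table 1.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
 & $\zeta=1$ & $\zeta=-1$, $N=2$ & $\zeta=-1$, $N>2$\\
\hline
$R$-matrix & Felder & Baxter & intermediate \cite{LOSZ}\\
\hline
Model & restricted $A^{(1)}_{N-1}$, hard hexagons & eight-vertex & Section \ref{weights}\\
\hline
Prediction & \cite{ABF,JMO,B80} & \cite{BB} & formula (\ref{lsp}) is new\\
\hline
\end{tabular}\\[2mm]
\textbf{Table 1.} Models for which (\ref{ctm}) is proved.
\end{center}

In particular, the spontaneous magnetization of the eight-vertex model is
$$
M_0=\prod_{n\ge1}\frac{1-x^{4n-2}}{1+x^{4n-2}}
$$
in the whole principal regime, as Barber and Baxter conjectured in 1973 (Corollary \ref{8v}). Hard hexagons are ordered at every activity above $(11+5\sqrt5)/2$, with Baxter's order parameter (Corollary \ref{hh}). Thus the critical exponents $\beta=\pi/16\mu$ and $\beta=1/9$, which are read off from these products in \cite{Book}, become theorems.

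The proof does not use quadrants. First we show that the winding number of the row transfer matrix is a quasi-local charge with integer spectrum. This allows us to carry the ground states from zero temperature to the given one. Then we prove an inequality between energy and entropy which the ground states saturate. The case of equality is a recursion relation for the density matrix of a half-line, and it determines the spectrum of this matrix.

Several ingredients have earlier sources. The normalization of the weights is that of the inversion relation method \cite{St}. The relation between corner transfer matrices and the boost $\sum jH_j$ goes back to \cite{Te,Th}. Their interpretation as density matrices appears in \cite{JM,PKL}, and is a lattice form of the Bisognano--Wichmann theorem \cite{BW}. Our transport of ground states is a variant of quasi-adiabatic continuation \cite{HW,BMNS}. Our inequality is a lattice analogue of the quantum null energy condition \cite{QNEC}. Complex interpolation is used to prove other entropy inequalities in \cite{Wi}.

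Two limitations should be stated. The infinite lattice is defined here as a limit of infinite cylinders, and other boundary conditions are not discussed. Characteristic classes of order $l\ge3$ are not covered, since we have no unitary form of their $R$-matrices.

Section 2 contains the definitions and the main theorem. Its two parts are proved in Sections 3 and 4. Section 5 treats the $\SLN$ models, with the theta function identities collected in the Appendix.

\section{Elliptic $R$-Matrices and IRF Models}

\subsection{Paths and Face Operators}

Fix a finite oriented graph in which every vertex has an incoming and an outgoing edge. Loops and multiple edges are allowed. The vertices are called heights. Let $V$ be the Hilbert space with the edges as an orthonormal basis, and put $n_0=\dim V$. Let $V^{(n)}\subset V^{\otimes n}$ be the span of the paths of length $n$.

For paths ${\bf e},{\bf f}$ of length $n$ with the same final height, let $E_{\bf ef}$ be the matrix unit which replaces the initial segment ${\bf f}$ of a path by ${\bf e}$. These operators span an algebra $\cA_n$, and $\cA_n\subset\cA_{n+1}$.

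A \emph{face operator} $X$ is an operator on $V^{(2)}$ which preserves the initial and the final height. We write $X_j$ for its action on the edges $j,j+1$ of a path. It commutes with $\cA_{j-1}$. Let $X^{e'f'}_{fe}$ be its matrix element
$$
\hbox{from}\quad a\stackrel{f}{\to}b\stackrel{e}{\to}c\qquad\hbox{to}\quad a\stackrel{e'}{\to}d\stackrel{f'}{\to}c\,.
$$
Given positive numbers $S_a$, the \emph{rotated operator} $\tilde X$ has the matrix element
\begin{equation}\label{rot}
\Big(\frac{S_aS_c}{S_bS_d}\Big)^{1/2}X^{e'f'}_{fe}\qquad
\hbox{from}\quad b\stackrel{e}{\to}c\stackrel{f'}{\leftarrow}d\qquad\hbox{to}\quad b\stackrel{f}{\leftarrow}a\stackrel{e'}{\to}d\,.
\end{equation}

\subsection{Unitary Elliptic $R$-Matrices}

The Boltzmann weights form a face operator $R(z)$. We impose the following conditions, with some $\kappa>0$ and $S_a>0$.

\begin{itemize}
\item (R1) Periodicity. $R(z)$ is holomorphic near the strip $0\le\re z\le\kappa$ and has a nonzero imaginary period.
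\item (R2) The Yang--Baxter equation. $R(0)=1$, and for imaginary $z,w$
\begin{equation}\label{ybe}
R_1(z)R_2(z+w)R_1(w)=R_2(w)R_1(z+w)R_2(z)\,.
\end{equation}
\item (R3) Unitarity. $R(z)$ is unitary for $\re z=0$.
\item (R4) Crossing unitarity. $\tilde R(z)$ is unitary for $\re z=\kappa$.
\item (R5) The low temperature limit. $R$ is the member $s=1$ of a family $R^s$, $0<s\le1$, which satisfies (R1)--(R4) with a common period. The numbers $\kappa$ and $\log S_a$ are continuous in $s$ and are $O(\log(1/s))$ as $s\to0$. The function $R^s(it)$ extends smoothly to $(s,t)\in[0,1]\times{\mathbb R}$, and $R^0(z)=e^{-zh}$ with a diagonal face operator $h=h(e,f)$. The sum of $h$ around every closed path is nonnegative. The periodic two-sided paths for which this sum is zero form a finite nonempty set. They are called \emph{ground paths}.
\end{itemize}

A ground path is determined by any one of its edges. Otherwise two different closed paths of zero energy would start with the same edge, and their concatenations would give infinitely many ground paths. So distinct ground paths differ at every site.

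For a ground path $g$, let $\cP(g)$ be the set of paths ${\bf e}=e_1e_2\ldots$ with $e_j=g_j$ for large $j$. Put
\begin{equation}\label{energy}
\cE({\bf e})=\sum_{j\ge1}j\,\big(h(e_j,e_{j+1})-h(g_j,g_{j+1})\big)\,.
\end{equation}

\subsection{Transfer Matrices and the Main Theorem}

Let $\cH_L$ be the span of the closed paths of length $L$. The row transfer matrix acts on it by
$$
\langle{\bf e}'|T(z)|{\bf e}\rangle=\sum_f\langle{\bf e}'f|R_L(z)\cdots R_1(z)|f{\bf e}\rangle\,.
$$
The operator $T(0)$ is the translation, and $-T'(0)T(0)^{-1}=\sum_jH_j$ with $H=-R'(0)$.

The usual argument, in which a face $R(z-w)$ is moved through two rows by (\ref{ybe}), gives $[T(z),T(w)]=0$. For imaginary $w$, the operator $T(w)^*$ is a row of faces $R(-w)$ with the transverse edges reversed. The same argument, with the moving face read in the rotated direction, gives $[T(z),T(w)^*]=0$. Here the rotated face is invertible for generic $z-w$ by (R4). Hence $\cH_L$ has an orthonormal basis of joint eigenvectors. We denote their eigenvalues by $\Lambda(z)$.

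For $\re z=0$ each term of the sum over $f$ is a block of a unitary operator. For $\re z=\kappa$ it is a block of the unitary operator $\tilde R_1\cdots\tilde R_L$, because the factors in (\ref{rot}) cancel along a closed row. By the maximum principle,
\begin{equation}\label{bound}
|\Lambda(z)|\le n_0\qquad(0\le\re z\le\kappa)\,.
\end{equation}

Let $\gA$ be the norm closure of $\bigotimes_{j\in\mZ}{\rm End}\,V$, and let $\gA_+$ be the subalgebra of the sites $j\ge1$. Below $L\to\infty$ through multiples of a common period of the ground paths.

\begin{theor}\label{main}
Assume {\rm(R1)--(R5)}. To every ground path $g$ there corresponds a periodic clustering state $\omega_g$ of $\gA$, and the following holds.

{\rm(i)} Let $0<\re z<\kappa$. The spectral radius of $T(z)$ stays between two positive constants as $L\to\infty$. Let $\psi_L$ be normalized joint eigenvectors which maximize $|\Lambda(z)|$, or which minimize the eigenvalue of $\sum H_j$. Then every weak limit point of the states $\langle\psi_L,\,\cdot\,\psi_L\rangle$ is a convex combination of the $\omega_g$.

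{\rm(ii)} The restriction of $\omega_g$ to $\gA_+$ is given by a density matrix in an irreducible representation. On its support this matrix equals $Z^{-1}S_a\,e^{-2\kappa D}$, where $a$ is the initial height. The pair $(a,D)$ is unitarily equivalent to the pair of diagonal operators $(a,\cE)$ on $\ell^2(\cP(g))$. In particular, (\ref{ctm}) holds in the state $\omega_g$, with the sum taken over ${\bf e}\in\cP(g)$.
\end{theor}

Suppose that $T(z)$ is a primitive nonnegative matrix. Its left and right Perron vectors coincide by normality. So the diagonal of the state in (i) is the distribution of one row of the model on the infinite cylinder.

In Sections 3 and 4 we rescale $z$ so that the period is $2\pi i$. Then $h$ has integer values. The product $\kappa\cE$ does not change.

\section{Ground States}

\subsection{Quasi-Local Operators}

For $y\in\gA$ let $y_{(j)}$ be its translate by $j$. Let $y^{[m]}$ be its normalized partial trace over the sites outside $[-m,m]$. The elements with $\|y-y^{[m]}\|=O(m^{-\infty})$ form a Fr\'echet algebra $\gA_\infty$. For such $y$, let $\Sigma_L(y)$ be the sum of the $L$ translates of $y^{[L/4]}$ around a ring of length $L$. We use the following standard consequences of the Lieb--Robinson bound \cite{LR,NSY,KS}.

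\begin{itemize}
\item (L1) Let $k_j(t)$, $j\in\mZ$, be self-adjoint and continuous in $t$ on a compact interval, with $k_j(t)_{(-j)}$ bounded in $\gA_\infty$. The equation $\dot U=i\sum_jk_j(t)\,U$, $U(0)=1$, defines automorphisms $y\mapsto U^*yU$ of $\gA$ as limits of the finite-volume ones. They act continuously on $\gA_\infty$, uniformly in $t$ and in the choice of origin. They are smooth in any parameter on which the $k_j$ depend smoothly and uniformly in $j$, and the derivatives are given by Duhamel's formula.
\item (L2) Let $k_j=k_{(j)}$, and let $U_L$ be generated by $\Sigma_L(k)$. Then
$$
U_L^*\,y^{[L/4]}\,U_L=(U^*yU)^{[L/4]}+O(L^{-\infty})\,,
$$
uniformly for $k,y$ in bounded subsets of $\gA_\infty$.
\end{itemize}

For $a\neq b$, let $\Pi_j^{ab}$ be the projector onto the configurations whose edge $j$ ends at $a$ and whose edge $j+1$ starts at $b$. The paths span the common kernel of these projectors. Let $\gB\subset\gA$ be their commutant. If an operator on $V^{(n)}$ preserves both end heights, its extension by zero lies in $\gB$.

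The partial trace of an element of $\gB$ over the sites $j\le0$ preserves the initial height of edge $1$. Indeed, a matrix element which keeps the final height of edge $0$ must keep this height too. It follows that $\gB$ is stable under partial traces over half-lines. In particular $\Sigma_L(y)$ preserves $\cH_L$ for $y\in\gB$, and we restrict it to $\cH_L$.

Call a family $y^s$, $0\le s\le1$, \emph{good} if it is a smooth map into $\gA_\infty\cap\gB$ and each of its derivatives at $s=0$ is supported on finitely many sites.

\subsection{Local Charges}

In this subsection $z=it$ with $0\le t\le2\pi$. All estimates are uniform in $t$ and $s$, and $\varrho<1$ may change from line to line. Put $J=-R'(z)R(z)^{-1}$, which is self-adjoint. Put $W_m=R_m(z)\cdots R_2(z)$ and $W_1=1$.

\begin{lem}\label{loc}
For $y\in\cA_2$, the distance from $W_myW_m^*$ to $\cA_m$ is at most $C\varrho^m\|y\|$.
\end{lem}

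\pf The derivative of (\ref{ybe}) in its first variable at zero gives
$$
R_2R_1'=R_2'R_1-H_1R_2R_1+R_2R_1H_2\,.
$$
Use this to move every derivative in $W_m'$ to the factor $R_m$:
$$
W_m'=-\Big(\sum_{j=2}^{m-1}(j-1)H_j+(m-1)J_m\Big)W_m+W_m\sum_{j=2}^{m-1}(j-1)H_{j+1}\,.
$$
The last sum commutes with $y$. So $W_myW_m^*$ is the evolution of $y$ during the time $t$ under a Hamiltonian $\sum_jG_j(t)$, where $G_j$ is a face operator on the edges $j,j+1$ and $\|G_j\|\le C_0j$.

Let $y'\in\cA_n$ have norm one. For $k\ge n$, let $y^{(k)}\in\cA_k$ be its evolution under $\sum_{j<k}G_j$ during a time interval of length $\tau$. Put $\delta_k=\|y^{(k+1)}-y^{(k)}\|$. Since $G_k$ commutes with $y^{(k-1)}$, Duhamel's formula gives $\delta_n\le2C_0n\tau$ and $\delta_k\le2C_0k\int\delta_{k-1}$. Hence
$$
\delta_k\le\binom{k}{n-1}(2C_0\tau)^{k-n+1}\,.
$$
If $2C_0\tau\le1/16$ and $k\ge2n$, this is at most $2^{-k}$. So during such an interval $\cA_n$ is carried into $\cA_{2n}$, up to a relative error $2^{1-2n}$. Divide $[0,t]$ into a fixed number $B$ of such intervals, and start with $n=\lfloor2^{-B}m\rfloor$.\epf

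Define the charge density
$$
q(t)=J_1+\sum_{m\ge2}d_m\,,\qquad d_m=W_mJ_1W_m^*-W_{m-1}J_1W_{m-1}^*\,,
$$
where each term is extended by zero. Then $q(0)=H_1$, and $q(t)=h_1$ at $s=0$.

The family $q(t)$ is good, uniformly in $t$. Indeed, $R_m$ commutes with $\cA_{m-1}$, so $\|d_m\|\le C\varrho^m$ by the lemma. Also $\|\partial_s^kd_m\|=O(m^k)$ for every $k$. By the Landau--Kolmogorov inequality all $s$-derivatives of $d_m$ decay exponentially. Further, at $s=0$ conjugation by $R_{j+1}R_j$ maps $\cA_j$ into $\cA_{j+1}$, because both factors are diagonal. The result commutes with all later factors. For large $m$, every term of $\partial_s^kd_m$ contains such a pair of undifferentiated factors. So $\partial_s^kd_m$ vanishes at $s=0$ for large $m$.

\begin{predl}\label{charges}
For $T=T(it)$ we have
$$
TT^*=1+O(\varrho^L)\,,\qquad -T'T^{-1}=\Sigma_L(q(t))+O(\varrho^L)\,.
$$
\end{predl}

\pf For a face operator $X$, let $T[X]$ be the transfer matrix with $R_1$ replaced by $X_1R_1$. For an operator $Y$ on $V^{(L+1)}$, let $Y_{ff'}$ be its block with respect to the last edge. By definition
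$$
T[X]\,T^*=\sum_{f,f'}\big(W_LX_1R_1E_{ff'}R_1^*W_L^*\big)_{ff'}\,,
$$
where $f$ and $f'$ have the same final height. By Lemma \ref{loc} the operator in brackets lies in $\cA_L$ up to $O(\varrho^L)$. For $Y\in\cA_L$ the blocks with $f\neq f'$ vanish, and $Y_{ff}$ is the restriction of $Y$ to the paths ending at the initial height $a$ of $f$. The sum of $E_{ff}$ over all $f$ starting at $a$ is the projector onto the paths starting at $a$.

So, up to $O(\varrho^L)$, the operator $T[X]T^*$ is the restriction to closed paths of an element of $\cA_L$ which approximates $W_LX_1W_L^*$. The choice $X=1$ gives the first formula. The second follows because $-T'$ is the sum of the translates of $T[J]$.\epf

\subsection{The Winding Number}

For large $L$ the eigenvalues have no zeros on the imaginary axis. So the integer
$$
\nu=-\frac1{2\pi}\int_0^{2\pi}\frac{\Lambda'(it)}{\Lambda(it)}\,dt
$$
is defined for each joint eigenvector. Put $\bar q=\frac1{2\pi}\int_0^{2\pi}q(t)\,dt$ and $\cN^s=\Sigma_L(\bar q)$. Then $\cN^0=\sum_jh_j$. For $s>0$, Proposition \ref{charges} shows that $\cN^s$ differs by $O(\varrho^L)$ from the self-adjoint operator with eigenvalues $\nu$. Hence, uniformly in $s\in[0,1]$,
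\begin{equation}\label{int}
e^{2\pi i\cN^s}=1+O(\varrho^L)\,.
\end{equation}

\begin{predl}\label{flow}
There is a good self-adjoint family $k^s$ such that the solution of $\partial_sU_L=i\Sigma_L(k^s)U_L$, $U_L|_{s=0}=1$, satisfies
$$
U_L^*\,\cN^s\,U_L=\cN^0+O(L^{-\infty})\,.
$$
\end{predl}

\pf Let $\tau_t$ be the automorphism of $\gA$ given by conjugation with $\exp(it\sum_j\bar q_{(j)})$. Put
$$
k^s=\frac1{2\pi}\int_0^{2\pi}(\pi-t)\,\tau_t(\partial_s\bar q)\,dt\,.
$$
At $s=0$ the map $\tau_t$ enlarges supports by at most one site on each side. So $k^s$ is good by (L1).

Let $Y(t)=e^{it\cN}(\partial_s\cN)e^{-it\cN}$ with $\cN=\cN^s$. By (L2) and integration by parts,
$$
i[\Sigma_L(k^s),\cN]=\frac{Y(0)+Y(2\pi)}2-\frac1{2\pi}\int_0^{2\pi}Y(t)\,dt+O(L^{-\infty})\,.
$$
By (\ref{int}) the first term is $\partial_s\cN+O(\varrho^L)$. The integral equals $-i\,\partial_s(e^{2\pi i\cN})\,e^{-2\pi i\cN}$. It is $O(\varrho^L)$, by (\ref{int}) and the bound $\partial_s^2e^{2\pi i\cN}=O(L^2)$. Therefore $\partial_s(U_L^*\cN U_L)=O(L^{-\infty})$.\epf

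In particular, for large $L$ all $\nu$ are nonnegative, and $\nu=0$ occurs. Let $\gamma_s(y)=\lim U_L^*yU_L$ be the automorphism given by (L1). It commutes with translations. We define
$$
\omega_g(y)=\langle g|\gamma_s(y)|g\rangle\,.
$$
This state is periodic and clustering, since the product state $|g\rangle$ is.

\subsection{Dominant Eigenvectors}

Now fix $s>0$.

\begin{lem}\label{harn}
There are positive constants $c$, $C$, $c(z)$ such that, for large $L$ and every joint eigenvalue,
$$
|\Lambda(z)|\le2n_0\,e^{-c(z)\nu}\quad(0<\re z<\kappa)\,,\qquad
-\re\frac{\Lambda'(it)}{\Lambda(it)}\ge c\,\nu-C\,.
$$
\end{lem}

\pf The function $\Lambda(z)\overline{\Lambda(-\bar z)}-1$ is $O(\varrho^L)$ on the imaginary axis and $O(C^L)$ in a fixed strip around it. By the three lines theorem it is small in a strip $|\re z|\le2\delta$, with $\delta$ independent of $L$. In that strip $\log|\Lambda|$ is therefore harmonic and $O(L)$.

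By (\ref{bound}), the function $\log(2n_0/|\Lambda|)$ is positive and superharmonic for $0\le\re z\le\kappa$. Its mean on the line $\re z=\delta$ i\-s $\log2n_0+\nu\delta+o(1)$. By Harnack's inequality it is at least $c_1\nu$ everywhere on this line. The minimum principle on the two sides of the line gives the first estimate. It also gives
$$
\log|\Lambda(z)|\le O(\varrho^L)+\delta^{-1}(\log2n_0-c_1\nu)\,\re z\qquad(0\le\re z\le\delta)\,.
$$
The second derivatives of $\log|\Lambda|$ are $O(L)$ there. Taking $z=it+1/L$ gives the second estimate.\epf

\begin{predl}\label{zero}
For every $t$, the sum of $\omega_g(q(t)_{(j)})$ over a period in $j$ is zero. In particular, the sum of $\omega_g(H_j)$ over a period is zero.
\end{predl}

\pf By Lemma \ref{harn} and Proposition \ref{charges}, $\Sigma_L(q(t))\ge-C$. Take the expectation in $U_L|g\rangle$ and divide by $L$. This shows that the sum in question is nonnegative. By Proposition \ref{flow} its average over $t$ is the sum of $h$ over a period of $g$, which is zero. It is continuous in $t$, so it vanishes identically.\epf

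\noindent\underline{\emph{Proof of Theorem \ref{main}(i)}:}\
Let $\psi$ be a normalized joint eigenvector with $\nu=0$. By Proposition \ref{flow}, $U_L^*\psi$ lies within $O(L^{-\infty})$ of the span of the ground paths. On that span the matrix of $\Sigma_L(\gamma_s(q(t)))$ is diagonal, because distinct ground paths differ at every site. Its diagonal entries are $O(L^{-\infty})$ by Proposition \ref{zero}. So $\Lambda'/\Lambda\to0$ uniformly on the imaginary axis. By (\ref{bound}) and the three lines theorem, $|\Lambda(z)|\to1$ for $0\le\re z<\kappa$. Together with (\ref{bound}) this proves the claim about the spectral radius.

Comparison with this eigenvector and Lemma \ref{harn} show that $\nu$ is bounded for the vectors $\psi_L$ of the theorem. Hence $\sum h_j$ has bounded expectation in the vectors $U_L^*\psi_L$. Any weak limit point $\varphi$ of the corresponding states is translation invariant, is supported on paths, and has $\varphi(h_1)=0$.

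The probabilities of pairs of consecutive edges in $\varphi$ form a circulation. It is a positive combination of closed paths, and all of them must have zero energy. So the diagonal of $\varphi$ is supported on ground paths. For ${\bf e}\neq{\bf f}$ we have $\varphi(E_{\bf ef})=\sum_e\varphi(E_{{\bf e}e,{\bf f}e})=0$ by the Cauchy--Schwarz inequality, since ${\bf e}e$ and ${\bf f}e$ cannot both be parts of ground paths. Thus $\varphi$ is a mixture of the states $|g\rangle$. By (L2) the limit of the states of $\psi_L$ is $\varphi\circ\gamma_s$.\epf

\section{Corner Transfer Matrices}

\subsection{Density Matrices of Half-Lines}

Replace each $k^s_{(j)}$ by its partial trace onto that half-line, $j\le0$ or $j\ge1$, which contains $j$. The resulting flow $\gamma_s^{\rm cut}$ preserves $\gA_+$. It fixes all $\Pi_j^{ab}$ and the initial height of edge $1$. The difference $b^s$ of the two generators is a good family. Therefore
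$$
\gamma_s(y)=u_s^*\,\gamma_s^{\rm cut}(y)\,u_s\,,\qquad \partial_su_s=i\gamma_s^{\rm cut}(b^s)\,u_s\,,\quad u_0=1\,,
$$
and $u_s$ is good as well.

The algebra $\gA_+$ acts irreducibly on the space spanned by all sequences of edges which eventually agree with $g$. Let $\pi_s$ be this representation composed with $\gamma_s^{\rm cut}$. Let $\rho$ be the reduced density matrix of the vector $u_s|g\rangle$ on the right half-line. Then
$$
\omega_g(y)=\tr\big(\rho\,\pi_s(y)\big)\qquad(y\in\gA_+)\,.
$$
Since $u_s\in\gB$, the matrix $\rho$ is supported on $\cK_0=\ell^2(\cP(g))$ and commutes with the initial height. Because $u_s$ is good, $\rho$ has the following properties.

\begin{itemize}
\item[(a)] It is continuous in $s\in[0,1]$ in the trace norm. At $s=0$ it is the projector onto $g$.
\item[(b)] For every $m$ it lies within $O(m^{-\infty})$, in the trace norm, of a positive operator of rank at most $C^m$. We call such density matrices \emph{tame}. They satisfy $\tr\,\rho\log^2\rho<\infty$.
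\item[(c)] For every $M$ there is a projector $Q$ of finite rank such that $\|(1-Q)\rho\|=O(s^M)$ as $s\to0$. This follows from Taylor's formula for $u_s$.
\end{itemize}

In the representation $\pi_s$ the first $j$ sites split off as a tensor factor. Let $\cK_j$ be the common kernel of the $\Pi_i^{ab}$, $i>j$, in the complementary factor. It is graded by the initial height of edge $j+1$. Let $\Phi_e:\cK_j\to\cK_{j+1}$ be the operator which removes the first edge if it equals $e$, and gives zero otherwise.

We regard a graded operator $X$ on $\cK_{j+1}$ also as the operator $\sum_e\Phi_e^*X\Phi_e$ on $\cK_j$. The operators $\pi_s(E_{\bf ef})$, where ${\bf e}$ and ${\bf f}$ have the same last edge, act irreducibly on $\cK_0$. So an operator on $\cK_0$ which comes from $\cK_j$ for every $j$ is a scalar. We omit $\pi_s$ from the notation of face operators.

For a graded density matrix $\rho_0$ on $\cK_0$, put
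$$
\rho_{j+1}=\sum_e\Phi_e\rho_j\Phi_e^*\,,\qquad \sigma_j=S^{-1}\rho_j\,,\qquad {\sf S}_j=-\tr_{\cK_j}\,\rho_j\log\sigma_j\,.
$$
Here $S$ acts on $\cK_j$ as multiplication by $S_a$, where $a$ is the initial height. Tameness is preserved by these partial traces and by mixtures. Complex powers of positive operators are defined as zero on the kernel.

\subsection{The Entropy Inequality}

\begin{predl}\label{qnec}
For every tame graded density matrix $\rho_0$,
\begin{equation}\label{ineq}
2\kappa\,\tr(\rho_0H_1)\ \ge\ {\sf S}_0-2{\sf S}_1+{\sf S}_2\,.
\end{equation}
In the case of equality, $\rho_0$ and $\rho_1$ have the same support in $\cK_0$, and on this support
\begin{equation}\label{eq}
\sigma_0^{\theta}=\sigma_1^{\theta}\,R_1(z)\,\sigma_2^{-\theta}\sigma_1^{\theta}\qquad(\theta=z/2\kappa\,,\ \ \re z=0)\,.
\end{equation}
\end{predl}

\pf Consider
$$
G(z)=\tr_{\cK_0}\big(\rho_0\,\sigma_0^{-\theta}\sigma_1^{\theta}\,R_1(z)\,\sigma_2^{-\theta}\sigma_1^{\theta}\big)\,,\qquad0\le\re\theta\le1/2\,.
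$$
Since $\rho_1\le n_0\rho_2$ on $\cK_1$, the operator $\rho_2^{-\theta}\rho_1^\theta$ extends to a bounded, weakly continuous function on this strip, holomorphic inside. The operator $\rho_0^{1-\theta}\rho_1^\theta$ is of trace class by H\"older's inequality. So $G$ is bounded and continuous in the strip and holomorphic inside. Clearly $G(0)=1$, and $|G|\le1$ for $\re z=0$ by (R3).

Now let $\re z=\kappa$. Substitute $R_1=\sum R^{e'f'}_{fe}\Phi_{e'}^*\Phi_{f'}^*\Phi_e\Phi_f$. With the heights named as in (\ref{rot}),
$$
G=\sum R^{e'f'}_{fe}\Big(\frac{S_aS_c}{S_bS_d}\Big)^{\theta}\,\tr\big(A_{fe'}B_{f'e}\big)\,,
$$
$$
A_{fe'}=\Phi_f\,\rho_0^{1-\theta}\,\Phi_{e'}^*\,,\qquad B_{f'e}=\rho_1^{\theta}\,\Phi_{f'}^*\Phi_e\,\rho_2^{-\theta}\rho_1^{\theta}\,.
$$
Since $\re\theta=1/2$, the Hilbert--Schmidt norms satisfy
$$
\sum\|A_{fe'}\|_2^2=\tr\rho_0=1\,,\qquad
\sum\|B_{f'e}\|_2^2=\|\rho_2^{1/2}\rho_2^{-\theta}\rho_1^\theta\|_2^2=\tr\rho_1=1\,.
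$$
The second equality uses $\sum\Phi_{f'}\rho_1\Phi_{f'}^*=\rho_2$. The scalar coefficients form the matrix $\tilde R(z)$, multiplied on both sides by diagonal unitary matrices. So $|G|\le1$ on this line by (R4). Hence $|G|\le1$ in the whole strip.

On the imaginary axis write $G=\langle\xi,w(z)\xi\rangle$. Here $\xi=\rho_0^{1/2}$, and $w(z)$ is the product of the five contractions which follow $\rho_0$ in the definition of $G$. Each of them is strongly continuous and fixes $\xi$ at $z=0$. Each is differentiable on $\xi$, because $\tr\rho_j\log^2\rho_j<\infty$. So $G$ has the following derivative at $0$ along the axis:
$$
c=-\tr(\rho_0H_1)+\frac1{2\kappa}({\sf S}_0-2{\sf S}_1+{\sf S}_2)\,.
$$
By the Phragm\'en--Lindel\"of principle $(G(z)-1)/z$ is bounded. It therefore tends to $c$ also from inside the strip. Thus $c\le0$, which is (\ref{ineq}). If $c=0$, Hopf's lemma applied to $1-\re G$ gives $G\equiv1$. Then $w(z)\xi=\xi$, which gives (\ref{eq}) on the support of $\rho_0$.

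It remains to compare the supports when $c=0$. Let $m(e)$ be the number of edges with the same final height as $e$, and put
$$
\rho'=\sum_e m(e)^{-1}\Phi_e^*\rho_1\Phi_e\,.
$$
This is a tame density matrix with partial trace $\rho_1$, and its support is that of $\rho_1$ in $\cK_0$. Suppose that this support is larger than that of $\rho_0$. Replace $\rho_0$ by $\rho^\epsilon=(1-\epsilon)\rho_0+\epsilon\rho'$. The entropy increases by at least $\epsilon\,{\sf D}(\rho'\|\rho^\epsilon)-O(\epsilon)$, where ${\sf D}$ is the relative entropy. By lower semicontinuity ${\sf D}(\rho'\|\rho^\epsilon)\to\infty$ as $\epsilon\to0$. All other terms of (\ref{ineq}) change by $O(\epsilon)$. So $\rho^\epsilon$ violates (\ref{ineq}) for small $\epsilon$, a contradiction.\epf

\subsection{The Recursion Relation}

Take $\rho_0=\rho$, and put $A_j(z)=\sigma_j^{z/2\kappa}$ and $F_j=A_{j+1}^{-1}A_j$. The operator $A_0(z)$ plays the role of Baxter's corner transfer matrix.

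\begin{predl}\label{rec}
The matrix $\rho$ has full support in $\cK_0$, and
\begin{equation}\label{recur}
F_j(z)=R_{j+1}(z)\,F_{j+1}(z)\qquad(\re z=0\,,\ j\ge0)\,.
\end{equation}
Moreover $\rho=Z^{-1}Se^{-2\kappa D}$, where $D$ has nonnegative integer eigenvalues of finite multiplicity, and the lowest one is $0$. The multiplicity of each eigenvalue at each initial height is independent of $s\in(0,1]$.
\end{predl}

\pf The matrix $\rho_j$ represents the restriction of $\omega_g$ to the sites $i>j$ in an irreducible representation. Such a matrix is determined by the state up to unitary equivalence. So ${\sf S}_j$ is periodic in $j$.

Apply (\ref{ineq}) to each $\rho_j$ and sum over a period. The right sides add up to zero. The left sides add up to zero by Proposition \ref{zero}. So equality holds for every $j$. Hence all $\rho_j$ have the same support in $\cK_0$. The projector onto it is then a scalar, so the support is full. Now (\ref{eq}) is (\ref{recur}).

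At $z=2\pi i$ we have $R=1$. So all $F_j(2\pi i)$ coincide, and they equal a scalar $\lambda$. Then $A_0(2\pi i)=\lambda^jA_j(2\pi i)$ for all $j$, so $A_0(2\pi i)$ is a scalar too. This means that the eigenvalues of $\sigma_0/\|\sigma_0\|$ have the form $e^{-2\kappa m}$ with $m\in\mZ_{\ge0}$.

By (a) this compact operator is norm continuous in $s\in(0,1]$. Hence its spectral projectors $P^s_m$ are norm continuous, and their ranks at each height are constant.\epf

\subsection{The Spectrum}

\noindent\underline{\emph{Proof of Theorem \ref{main}(ii)}:}\
By Proposition \ref{rec} it is enough to find the multiplicities for small $s$.

\emph{Compactness.} By (a), $\|\rho\|\to1$ as $s\to0$. By the bounds on $\kappa$ and $S_a$ in (R5), it follows that $\rho\ge s^{C_m}$ on the range of $P_m^s$ for small $s$. Apply (c) with $M>C_m$. We get a projector $Q$ of finite rank with $\|(1-Q)P_m^s\|\to0$. So, along some sequence $s\to0$, every $P_m^s$ converges in norm to a projector $P_m$. The $P_m$ are mutually orthogonal, commute with the initial height, and have the same ranks at each height as the $P_m^s$.

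\emph{Commutation relations.} Let $y=\pi_s(E_{\bf ef})$, where the paths have length $n$ and the same last edge. Put
$$
\Delta_i=h(e_i,e_{i+1})-h(f_i,f_{i+1})\quad(i<n)\,,\qquad\Delta=\sum_{i<n}i\,\Delta_i\,.
$$
The operators $A_n$ and $F_n$ commute with $y$. For $j<n$, relation (\ref{recur}) gives $F_j=R_{j+1}\cdots R_nF_n$. Since $R^s(z)\to e^{-zh}$, we obtain
$$
F_j^{-1}yF_j=\exp\Big(z\sum_{j<i<n}\Delta_i\Big)\,y+o(1)
$$
in norm as $s\to0$, uniformly for $z\in[0,2\pi i]$. Now $A_0=A_nF_{n-1}\cdots F_0$, and $A_0$ is a scalar multiple of $e^{-zD}$. Therefore
$$
e^{zD}\,y\,e^{-zD}=e^{z\Delta}\,y+o(1)\,.
$$
Multiply by $P_m^s$ on the right and take the Fourier coefficient in $z$. This gives $yP_m^s=P_{m+\Delta}^s\,yP_m^s+o(1)$. Also $y\to E_{\bf ef}$ in norm. Hence $E_{\bf ef}$ maps the range of $P_m$ into the range of $P_{m+\Delta}$.

\emph{Conclusion.} The $E_{\bf ef}$ act irreducibly, so $\sum P_m=1$. The operator $D^0=\sum mP_m$ has the same commutation relations with all $E_{\bf ef}$ as the diagonal operator $\cE$. So $e^{itD^0}e^{-it\cE}$ is a scalar, and $D^0=\cE+{\rm const}$. The constant is absorbed into $Z$.\epf

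\section{IRF Models Related to $\SLN$}

\subsection{The Boltzmann Weights}\label{weights}

Let $N=pl\ge2$ with $l\in\{1,2\}$. The characteristic class is $\zeta=e^{2\pi i/l}$. Fix $0<x<1$ and $r>p$. If $p>1$, we take $r$ to be an integer. The theta function $[v]$, the Kronecker function $\phi$ and the scalar factor $\eta$ are defined in the Appendix. The additive variable $v$ is related to $z$ by $e^{-z}=x^{2v}$.

The heights are the vectors $a\in\mZ^p$, taken modulo $(1,\ldots,1)$, with
$$
a_1>\ldots>a_p>a_1-r\,.
$$
They correspond to the dominant weights of $\widehat{\mathfrak{sl}}_p$ of level $r-p$. Put $a_{ij}=a_i-a_j$, and let $\delta_i$ be the unit vectors. If $a$ and $a+\delta_i$ are heights, we join them by $l$ edges. These carry the labels $I=i+p\alpha\in\{1,\ldots,N\}$, $0\le\alpha<l$.

Consider a path with labels $I_t=i_t+p\alpha_t$ and heights $a^t=a^{t-1}+\delta_{i_t}$. Put
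$$
y_t=a^{t-1}_{i_t}-r\alpha_t\,,\qquad y_{tt'}=y_t-y_{t'}\,.
$$
Let $X_t$ add $1$ to $\alpha_t$ modulo $l$. Define
\begin{equation}\label{B}
B_{tt'}(v)=\sum_{m=0}^{l-1}\phi(v+mr,\,y_{tt'}+mr)\,(X_tX_{t'})^m\,.
\end{equation}
Let $\Psi_1$ interchange the labels $I_1$ and $I_2$, with the coefficient $\sqrt{\wp(1)-\wp(y_{12})}\ge0$. This coefficient vanishes if $i_1=i_2$, and also if the new sequence is not a path. The $R$-matrix is
\begin{equation}\label{R}
R_1(z)=\eta(v)\,\frac{[v][1]}{[0]'}\,\big(B_{12}(v)+\Psi_1\big)\,.
\end{equation}

This is the $R$-matrix of \cite[Theorem 3.1]{LOSZ}, multiplied by the permutation and written in a symmetric gauge, with the dynamical parameter restricted to an alcove. For $l=1$ it gives the weights of \cite{JMO} in regime III, and those of \cite{ABF} if $N=2$. Since the normalization matters, we check (R2)--(R4) directly in the Appendix.

\subsection{Local State Probabilities}

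Let $\{n\}\in\{0,\ldots,N-1\}$ denote the residue of $n$ modulo $N$, and put
$$
\Theta(w)=\prod_{n\ge0}(1-wx^{2rn})(1-w^{-1}x^{2r(n+1)})\,.
$$

\begin{theor}\label{sln}
The $R$-matrix (\ref{R}) satisfies {\rm(R1)--(R5)} with $e^{-\kappa}=x^N$ and $S_a=\prod_{i<j}[a_{ij}]$. The ground paths are those with $I_{t+1}\equiv I_t+1$ modulo $N$. For every $0<x<1$, the probability of the height $a$ in the state $\omega_g$ is
\begin{equation}\label{lsp}
P(a)=\frac1Z\prod_{1\le i<j\le p}\Theta(x^{2a_{ij}})\sum_{{\bf e}\in\cP(g),\ a^0=a}x^{2\sum_{t\ge1}t\,\{I_{t+1}-I_t-1\}}\,.
\end{equation}
\end{theor}

\pf Conditions (R2)--(R4) and holomorphy in the strip are proved in the Appendix.

Put $h_0=(r-1)/rN$, and let $\bar y\in(0,lr)$ be the residue of $y=y_{12}$ modulo $lr$. Suppose first that $r$ is an integer. For imaginary $z$ and $x\to0$, the product formulae give
$$
\eta(v)[v][1]=e^{h_0z}(1-e^{-z})\big(1+O(x)\big)\,,\qquad
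\frac{\phi(v,y)}{[0]'}=\frac{e^{-z\bar y/lr}}{1-e^{-z}}\big(1+O(x)\big)\,.
$$
After division by $[0]'$, the term $m=1$ of (\ref{B}) and the operator $\Psi_1$ are $O(x)$. Each entry of $R$ has the form $e^{cz}$, with $lrNc\in\mZ$, times a $2\pi i$-periodic function which is analytic in $x$ up to $x=0$. So we obtain periodicity, and the family $x\mapsto sx$ is smooth with
$$
h=\frac{\bar y}{lr}-h_0\,.
$$
If $p=1$ and $r$ is real, the entries are powers of $e^{z/2}$ times functions analytic in $x$ and $x'=x^{r-1}$. In this case $h$ takes the values $0$ and $1/2$, and we use the family $(sx,sx')$.

The inequalities defining the heights give $\bar y=y+lr\chi$, where $\chi=1$ if $I_1\ge I_2$ and $\chi=0$ otherwise. Along a closed path of length $L$ we have $y_{L+1}-y_1=L/p$. Therefore
$$
N\sum_th_t=N\sum_t\chi_t-L=\sum_t\{I_{t+1}-I_t-1\}\,.
$$
This identifies the ground paths and completes the proof of (R5).

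It remains to simplify (\ref{ctm}). Choose the lift $a^t\in\mZ^p$ of each path so that it agrees with a fixed lift of $g$ for large $t$. In each sum below the value on $g$ is subtracted termwise, and $\simeq$ means equality up to a constant independent of the path. Summation by parts gives
$$
\sum t\,(y_t-y_{t+1})\simeq\sum y_t\simeq-\tfrac12|a|^2-r\sum\alpha_t\,.
$$
Hence $2N\cE\simeq2N\sum t\chi_t-2p\sum\alpha_t-p|a|^2/r$. The power of $x$ in front of $\prod\Theta(x^{2a_{ij}})$ in $S_a$ is
$$
\sum_{i<j}\big(a_{ij}^2/r-a_{ij}\big)\simeq p|a|^2/r-2\sum i_t\,.
$$
The total exponent is $2N\sum t\chi_t-2\sum I_t\simeq2\sum t\{I_{t+1}-I_t-1\}$.\epf

For $l=1$ the sum in (\ref{lsp}) is, up to a power of $x$, a branching function of the tensor product of $\widehat{\mathfrak{sl}}_N$-modules of levels $r-N-1$ and $1$. The product is a principally specialized character, up to a factor independent of $a$ \cite{JMO,JMMO}. So (\ref{lsp}) is the formula of Jimbo, Miwa and Okado. For $N=2$ it is the formula of Andrews, Baxter and Forrester in regime III.

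\subsection{The Eight-Vertex Model}

Let $p=1$, $l=2$, and put ${\sf s}(v)=[v]_{2r}/[v+r]_{2r}$. This is a constant multiple of Baxter's function ${\rm snh}$ with the nome $x^{2r}$. Up to the sign of $w_b$, the entries of (\ref{R}) are
$$
w_a:w_b:w_c:w_d={\sf s}(1-v):{\sf s}(v):{\sf s}(1):{\sf s}(1){\sf s}(v){\sf s}(1-v)\,.
$$
That sign affects none of (R1)--(R5). For $r>1$ and $0<v<1$ these ratios cover all positive weights with $w_c>w_a+w_b+w_d$ \cite[Ch.~10]{Book}.

We use the Ising form of the model. The heights are spins $\pm1$, and every ordered pair of heights is joined by one edge. A face has the weight $w_c$ if the spins agree on both diagonals, and $w_d$ if they agree on neither. It has the weight $w_a$ if they disagree only on the diagonal along the row, and $w_b$ if they disagree only on the other one.

\begin{cor}\label{8v}
Let $w_c>w_a+w_b+w_d$. In every limit of the row distributions on infinite cylinders,
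$$
\lim_{n\to\infty}\langle\sigma_0\sigma_{2n}\rangle=M_0^2\,,\qquad
M_0=\prod_{n\ge1}\frac{1-x^{4n-2}}{1+x^{4n-2}}\,.
$$
\end{cor}

\pf The substitution $(-1)^{\alpha_t}=(-1)^t\sigma_{t-1}\sigma_t$ turns the face operator into the vertex one. The rotated blocks of the two operators differ only by permutations of rows and columns and by signs. So (R1)--(R5) hold with $S=1$ and $e^{-2\kappa}=x^4$. Here $h=1/2$ if $\sigma_{t-1}\neq\sigma_{t+1}$, and $h=0$ otherwise.

There are four ground paths. In (\ref{ctm}) the variables $\sigma_{t-1}\sigma_{t+1}$ are independent, and the value $-1$ has the weight $x^{2t}$. The spin $\sigma_0$ is their product over odd $t$, times the value of the even spins in $g$. Hence $\omega_g(\sigma_{2n})=\pm M_0$, with a sign independent of $n$. The transfer matrix has positive entries. The claim now follows from Theorem \ref{main}(i) and clustering.\epf

\subsection{Hard Hexagons}

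Let $l=1$, $N=3$, $r=5$ and $v=1$. This point lies inside the strip $0<\re v<3/2$. There are six heights, two in each class modulo the root lattice. In each class one height is a vertex of the alcove. We call it occupied ($n=1$), and the other one empty ($n=0$). No edge joins two occupied heights.

Put $\Delta=[2]/[1]$. For the triples $(n_an_bn_c)$ of a path $a\to b\to c$ we find:
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$n_an_bn_c$ & $100$, $001$ & $010$ & $000$ & $101$\\
\hline
$\bar y$ & $1$ & $2$ & $3$ & $4$\\
\hline
diagonal weight $[\bar y+1]/[\bar y]$ & $\Delta$ & $1$ & $\Delta^{-1}$ & $0$\\
\hline
\end{tabular}
\end{center}
The off-diagonal weight between $010$ and $000$ is $\Delta^{-1/2}$. So every face has the weight
$$
\Delta^{-1}\,\Delta^{2(n_a+n_c)+(n_b+n_d)/2}\,(1-n_an_c)\,.
$$
This is the hard hexagon model with activity $\Delta^5$. The activity tends to infinity as $x\to0$, and to $(11+5\sqrt5)/2$ as $x\to1$. So it takes every value above the latter number.

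\begin{cor}\label{hh}
Let the activity be $\Delta^5>(11+5\sqrt5)/2$. As $L\to\infty$ through multiples of $3$, the row distribution on the infinite cylinder tends to the equal mixture of three clustering states. In each of them, the density on one sublattice exceeds the density on the other two by
$$
\prod_{n\ge1}\frac{(1-x^{2n})(1-x^{10n})}{(1-x^{6n})^2}\,.
$$
\end{cor}

\pf Up to a scalar, $T$ is the tensor product of the primitive transfer matrix of hard hexagons and the cyclic shift of the three classes. In the variables $n_t$ the ground paths are the three translates of $\ldots100100\ldots$\,. Theorem \ref{main}(i) and translation invariance give the first claim.

The table gives $\bar y=3-n_t-2(n_{t-1}+n_{t+1})+5n_{t-1}n_{t+1}$. Also $S_{\rm empty}=\Delta S_{\rm occupied}$. So (\ref{ctm}) becomes
$$
\frac{P(n_0=1)}{P(n_0=0)}=\frac{x^{-12/5}}{\Delta}\,\frac{F(1)}{F(0)}\,,\qquad
F(n_0)=\sum_{n_1,n_2,\ldots}x^{6\sum_{t\ge1}t\,(n_{t-1}n_{t+1}-n_t+n_t^g)}\,,
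$$
where $n^g_t$ are the occupation numbers of $g$. These are Baxter's sums for regime II, with his $x$ equal to our $x^2$. Their evaluation in \cite[Ch.~14]{Book} gives the stated product. It uses identities of Rogers--Ramanujan type which are proved in \cite{An}.\epf

\section{Appendix: Elliptic Functions}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection{Definitions}

For $\varpi>0$ put
$$
[v]_\varpi=x^{v^2/\varpi-v}\prod_{n\ge0}(1-x^{2v+2\varpi n})(1-x^{-2v+2\varpi(n+1)})\,,\qquad[v]=[v]_r\,.
$$
This is the odd theta function for the lattice $\varpi\mZ+\tau\mZ$, where $\tau=\pi i/\log(1/x)$. It is positive for $0<v<\varpi$. Let $\wp$ be the Weierstrass function of $r\mZ+\tau\mZ$, so that
$$
\wp(1)-\wp(y)=\frac{[0]'^{\,2}\,[y+1][y-1]}{[1]^2[y]^2}\,.
$$
The Kronecker function
$$
\phi(v,y)=\frac{[0]_{lr}'\,[v+y]_{lr}}{[v]_{lr}\,[y]_{lr}}
$$
has the period $lr$ in each variable. It satisfies $\phi(v,y+\tau)=e^{-2\pi iv/lr}\phi(v,y)$, and Fay's identity
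\begin{equation}\label{fay}
\phi(u,y)\phi(v,y')=\phi(u+v,y)\phi(v,y'-y)+\phi(u+v,y')\phi(u,y-y')\,.
\end{equation}

With $\xi=x^{2m}$ in the $m$-th term, define
\begin{multline*}
\log\eta(v)=\Big(1-\frac1r+v-\frac{v^2}r-2h_0v\Big)\log x\\
+\sum_{m\ge1}\frac{(\xi+\xi^{r-1}-\xi^N-\xi^r)\,\xi^v+(\xi^N+\xi^r-\xi^{N+1}-\xi^{N+r-1})\,\xi^{-v}}{m(1-\xi^r)(1-\xi^N)}\,.
\end{multline*}
The series converges near the strip $0\le\re v\le N/2$, because $r>p\ge N/2$. Since $[v]B_{12}(v)$ is entire, $R$ is holomorphic there. Comparison with
$$
\log[v]=\Big(\frac{v^2}r-v\Big)\log x-\sum_{m\ge1}\frac{\xi^v+\xi^{r-v}}{m(1-\xi^r)}\qquad(0<\re v<r)
$$
gives the two inversion relations
\begin{equation}\label{inv}
\eta(v)\eta(-v)[1+v][1-v]=1\,,\qquad\eta(v)\eta(N-v)[v][N-v]=1\,.
\end{equation}

\subsection{The Yang--Baxter Equation and Unitarity}

View the $a_i$ as particles on a circle of length $r$. Then $y_t$ modulo $r$ is the site vacated at step $t$. For $r\neq2$ the same site cannot be vacated twice within three steps, so $y_{12},y_{23},y_{13}\notin r\mZ$. The case $p=1$, $r=2$ follows by continuity in $r$.

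The operators $\Psi_1,\Psi_2$ permute the indices of $y_t$ and $X_t$ and satisfy the braid relation. Moreover $\Psi_1^2=\wp(1)-\wp(y_{12})$. The operators (\ref{B}) satisfy
\begin{equation}\label{skew}
B_{21}(v)=-B_{12}(-v)\,,\qquad B_{12}(v)B_{12}(-v)=\wp(y_{12})-\wp(v)\,,
\end{equation}
\begin{equation}\label{aybe}
B_{23}(v)B_{13}(u)=B_{13}(u+v)B_{21}(v)+B_{12}(u)B_{23}(u+v)\,.
\end{equation}
In the second formula of (\ref{skew}), $\phi(v,y)\phi(-v,y)$ is a difference of Weierstrass functions for the period $lr$. For $l=2$ the two terms containing $X_1X_2$ cancel. The coefficient of $X_1^mX_2^{m'}X_3^{m+m'}$ in (\ref{aybe}) is (\ref{fay}) at the point
$$
\big(u+mr,\ v+m'r,\ y_{13}+(m+m')r,\ y_{23}+m'r\big)\,.
$$
Permuting the indices in (\ref{aybe}) and using (\ref{skew}), we also get
\begin{equation}\label{aybe2}
B_{13}(u)B_{12}(v)=B_{12}(u+v)B_{23}(u)+B_{32}(v)B_{13}(u+v)\,.
\end{equation}

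Substitute $B+\Psi$ into (\ref{ybe}). The terms containing both $\Psi_1$ and $\Psi_2$ cancel in pairs. The terms with a single factor $\Psi$ cancel by (\ref{aybe}) and (\ref{aybe2}). By (\ref{skew})--(\ref{aybe2}), the difference of the two terms without $\Psi$ is
$$
\big(\wp(y_{12})-\wp(y_{23})\big)B_{13}(u+v)\,.
$$
It cancels the remaining terms $(\Psi_1^2-\Psi_2^2)B_{13}(u+v)$. The residue of $B_{12}$ at $v=0$ is $1$, so $R(0)=1$. This proves (R2).

By (\ref{skew}), $(B_{12}(v)+\Psi_1)(B_{12}(-v)+\Psi_1)=\wp(1)-\wp(v)$. Then (\ref{inv}) gives $R(z)R(-z)=1$. For real $z$ the matrix $R(z)$ is real and symmetric. This proves (R3).

\subsection{Crossing Unitarity}

Let $\re v=N/2$, so that $\bar v=N-v$. By (\ref{inv}), $|\eta(v)[v]|=1$. So we must show that the rotation of $\frac{[1]}{[0]'}(B_{12}+\Psi_1)$ is unitary. It is block diagonal with respect to the heights $b,d$ of (\ref{rot}).

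Let $b\neq d$, say $b=a+\delta_i$ and $d=a+\delta_j$. If $b$ and $d$ are heights, so are $a$ and $c=a+\delta_i+\delta_j$. Only $\Psi_1$ contributes to this block, and
$$
\frac{S_aS_c}{S_bS_d}=\frac{[a_{ij}]^2}{[a_{ij}+1][a_{ij}-1]}\,.
$$
So the block is a permutation matrix.

Let $b=d$. The block splits according to $m$ in (\ref{B}). Put $v'=v+mr$, and $b_I=b_i-r\alpha$ for $I=i+p\alpha$. Up to a permutation of rows, the part with a given $m$ is
$$
M_{IJ}(v')=\sqrt{A_IC_J}\ \phi(v',\,b_I-1-b_J)\,,\qquad
A_I=\frac{[1]}{[0]'}\frac{S_{b-\delta_i}}{S_b}\,,\quad C_J=\frac{[1]}{[0]'}\frac{S_{b+\delta_j}}{S_b}\,.
$$
Here $I$ and $J$ run over the labels for which $b-\delta_i$ and $b+\delta_j$ are heights. Consider
$$
F(y)=\prod_{k=1}^p\frac{[y-b_k+1]}{[y-b_k]}\,.
$$
Modulo $lr\mZ+\tau\mZ$, its zeros are the points $b_I-1$, with $F'=-1/A_I$. Its poles are the points $b_J$, with residues $C_J$. In particular $M$ is a square matrix. The function
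$$
F(y)\,\phi(v',\,b_I-1-y)\,\phi(N-v',\,b_{I'}-1-y)
$$
is elliptic for this lattice, because $N=pl$. The sum of its residues vanishes, so
$$
\sum_JC_J\,\phi(v',b_I-1-b_J)\,\phi(N-v',b_{I'}-1-b_J)=\delta_{II'}/A_I\,.
$$
That is, $M(v')M(N-v')^T=1$. Since $l\le2$, we have $N-v'\equiv\overline{v'}$ modulo $lr$. Hence $MM^*=1$, which proves (R4).

\end{document}
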